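# Finite-time blow-up for the gravitational Vlasov–Poisson–Landau system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the three-dimensional gravitational Vlasov–Poisson–Landau system, with the Landau–Coulomb collision operator, break down in finite time. This happens for every spherically symmetric initial datum of negative energy whose tail satisfies a weak lower bound. Such data are dense among all spherically symmetric data of negative energy. The result is a rigorous form of the gravothermal catastrophe of stellar dynamics.

## 1. Introduction

For $x,v\in\mathbb R^3$ we consider

$$\partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=Q(f,f),\qquad \phi=-|x|^{-1}*\rho,\quad \rho=\int f\,dv, \tag{1.1}$$

$$Q(f,f)=\nabla_v\cdot\int\Phi(v-v_*)\,(f_*\nabla f-f\nabla f_*)\,dv_*,\qquad \Phi(z)=\frac{\Pi(z)}{|z|}.$$

Here $\Pi(z)$ is the projection onto $z^\perp$, and a subscript $*$ means evaluation at $v_*$. Any positive gravitational constant and collision strength reduce to (1.1) by a change of units. The mass $M$ and the energy $E=K-W$ are conserved, where

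$$K=\frac12\iint|v|^2f,\qquad W=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}.$$

We call $f$ *spherically symmetric* if $f(Ox,Ov)=f(x,v)$ for all orthogonal $O$. Let $X$ be the space with norm

$$\|f\|_X^2=\sum_{|\alpha|\le12}\|\langle x,v\rangle^{30}\partial^\alpha_{x,v}f\|_{L^2}^2,\qquad \langle x,v\rangle^2=1+|x|^2+|v|^2 .$$

The system is locally well posed for nonnegative data in $X$ (Proposition 2.1).

**Theorem 1.1.** *Let $f_0\in X$ be spherically symmetric with $E<0$. Assume that for some $c,C>0$,*

$$f_0(x,v)\ge c\,R^{-C\log\log R},\qquad R=20+|x|+|v|. \tag{1.2}$$

*Then the solution of (1.1) has a finite lifespan $T_*$, and $\|f(t)\|_X\to\infty$ as $t\uparrow T_*$.*

Condition (1.2) allows all polynomial tails and some Schwartz functions. A simple example is $\lambda\langle x,v\rangle^{-34}$ with $\lambda$ large. More generally, if $0\le h\in X$ is spherically symmetric with negative energy, then $h+\delta\langle x,v\rangle^{-34}$ blows up for all small $\delta>0$. Here $h$ may be a stable steady state of the collisionless system, and the collisions may be arbitrarily weak.

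### Earlier work

Without collisions, (1.1) has global smooth solutions, by Pfaffelmoser [P] and Lions–Perthame [LP]. So does the homogeneous Landau–Coulomb equation, by Guillen–Silvestre [GS].

For the electrostatic Vlasov–Poisson–Landau system, Guo [G] proved global existence near Maxwellians. Flynn [F] proved local well-posedness for large data and suggested that global well-posedness is plausible. Without a field, global solutions are known for a class of data near vacuum [L], and for large data in the Landau–Fermi–Dirac equation [GH].

Finite-time singularities have been constructed for the Landau equation [BCG] and the cutoff Boltzmann equation [JS] with very hard potentials $\gamma\in(\sqrt3,2]$, by lifting Euler implosions. That mechanism is essentially excluded for soft potentials, including the Coulomb case $\gamma=-3$ [GHS]. Certain self-similar singularities of (1.1) are excluded in [BGS]. Singularities of homoenergetic solutions, which have infinite mass, are studied in [CGN].

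Jang and Kim [JK] state a breakdown result for a gravitational model with the isotropic Krieger–Strain operator, which does not conserve energy. They use the second moment $I=\iint|x|^2f$, and suggest the same approach for (1.1). However, for (1.1) the quantity $I''=2K+2E$ is not constant. The same identity holds without collisions, so it cannot by itself give blow-up.

In astrophysics, the collisional collapse of a bound cluster has been expected since Antonov [A] and Lynden-Bell–Wood [LW]. It is observed numerically for the orbit-averaged equation [C].

To my knowledge, Theorem 1.1 is the first proof of blow-up from smooth data of finite mass and energy for an equation with the Landau–Coulomb operator. It shows that any proof of the global regularity suggested in [F] must use the sign of the force or the periodic setting. It does not decide the electrostatic or field-free cases, and it gives no rate or profile for the singularity. I do not know whether (1.2) can be removed.

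### Method

Suppose the solution is global, and let $A=\int_0^TW\,dt$. Along a sequence $T\to\infty$, the total entropy production is $O(\log A)$. On the other hand, negative energy forces a core of some mass $\mu$ to be present for $N$ dynamical times, with $\mu^2N\gtrsim A/\log A$. A typical dynamical time therefore produces much less entropy than $\mu^2$.

At that level the core is almost collisionless, and almost no particles evaporate. Its velocity support is nevertheless closed under collisions, so the core is cold dust. Dust must fall to the centre, and an entropy bound shows that it cannot fall that far.

We use an interaction functional of the kind introduced by Bony [B], and the truncated entropy inequality of [GGIV]. We also use the view of Landau collisions as diffusion on collision spheres (see [GS]), and a support-spreading argument in the spirit of Carleman.

Throughout, $\chi$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Implicit constants may depend on $f_0$.

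## 2. Preliminaries

Write $\bar a[f]=\Phi*_vf$. Since $\partial_{ij}\Phi_{ij}=-8\pi\delta_0$, we have $Q(f,f)=\bar a[f]:\nabla_v^2f+8\pi f^2$.

**Proposition 2.1.** *For $0\le f_0\in X$ there is a unique maximal solution $0\le f\in L^\infty_{loc}([0,T_*);X)$. If $T_*<\infty$, then $\|f(t)\|_X\to\infty$. Spherical symmetry is preserved.*

*Proof.* Given $h\ge0$ with $\sup_t\|h\|_X\le R$, consider

$$\partial_tf+v\cdot\nabla_xf-\nabla\phi[h]\cdot\nabla_vf=\bar a[h]:\nabla_v^2f+8\pi hf .$$

The derivatives of $\bar a[h]$, $\nabla\phi[h]$ and $h$ of order at most $8$ are $O(R)$ in $L^\infty$. Those of order at most $12$ are $O(R)$ in $L^2_xL^\infty_v$ for the first two coefficients, and in $L^2$ for the third.

In the weighted energy estimate, the undifferentiated diffusion gives the dissipation $\sum_\alpha\int\langle x,v\rangle^{60}\bar a\nabla_v\partial^\alpha f\cdot\nabla_v\partial^\alpha f$, up to $O(R\|f\|_X^2)$. Terms with exactly one derivative on $\bar a$ are absorbed by this dissipation through Oleinik's inequality [SV, Lemma 3.2.3]. It states that for a matrix function $\bar a\ge0$ and a symmetric matrix $S$,

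$$|\partial\bar a:S|^2\lesssim\|\partial^2\bar a\|_\infty\operatorname{tr}(S\bar aS).$$

All other terms are bounded by Sobolev embedding. Hence $\frac d{dt}\|f\|_X^2\lesssim(1+R)\|f\|_X^2$.

The estimate persists after adding $\epsilon\Delta_{x,v}f$, so the linear problem has a nonnegative solution. The same estimate without derivatives shows that $h\mapsto f$ is a contraction in $L^\infty_tL^2(\langle x,v\rangle^{60})$ on a ball of $L^\infty_tX$, for a time depending only on $\|f_0\|_X$. The assertions follow. ∎

These solutions are classical, and their decay justifies the computations below.

### Radial form

Let $r=|x|$. Let $w$ be the radial velocity and $q$ the tangential speed. Put $g(t,r,v)=4\pi r^2f(t,re_1,v)$, so that $w=v_1$, $q=|(v_2,v_3)|$, and $g$ is axisymmetric in $v$. Define

$$\sigma=\int g\,dv,\qquad j=\int gw\,dv,\qquad m(t,r)=\int_0^r\sigma,\qquad F=\frac m{r^2}.$$

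Then $\partial_tm=-j$ and $W=\frac12\int m^2r^{-2}dr=\int m\sigma r^{-1}dr$. With $z=v-v_*$ and $Z=\nabla\log g-\nabla\log g_*$, set

$$b(t,r)=\iint gg_*\,z_1^2,\qquad d(t,r)=\iint gg_*\,\frac{|\Pi Z|^2}{|z|}.$$

On functions $\psi(t,r,w,q)$ the transport operator is

$$\mathcal T=\partial_t+w\partial_r+\Big(\frac{q^2}r-F\Big)\partial_w-\frac{wq}r\partial_q .$$

The symmetric weak form of $Q$ and the Cauchy–Schwarz inequality give, with $\kappa=1$,

$$\partial_t\!\int g\psi\,dv+\partial_r\!\int gw\psi\,dv=\int g\,\mathcal T\psi\,dv+\mathcal C[\psi], \tag{2.1}$$

$$|\mathcal C[\psi]|\le\frac\kappa{r^2}\,d^{1/2}\Big(\iint gg_*\frac{|\Pi(\nabla\psi-\nabla\psi_*)|^2}{|z|}\Big)^{1/2}. \tag{2.2}$$

These two relations are invariant under $(t,w)\mapsto(-t,-w)$.

The function $\psi=\zeta(r)\,m\,w$ is linear in $v$, so $\mathcal C[\psi]=0$. Since $\sigma\int gw^2\,dv-j^2=b/2$, we obtain the Morawetz–Bony identity

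$$\frac d{dt}\int\zeta mj\,dr=\int\Big[\frac{\zeta b}2+m\int g\Big(\zeta'w^2+\frac{\zeta q^2}r\Big)dv-\frac{\zeta m^2\sigma}{r^2}\Big]dr. \tag{2.3}$$

### Rescaling

Measure mass, length and speed in units $\mu,r_0,V$, and time in units $r_0/V$. Then (2.1) and (2.2) keep their form, with $F$ multiplied by $r_0/V^2$ and $\kappa$ multiplied by $\mu/(r_0^2V^4)$.

We call the choice $V^2=\mu/r_0$ the *$(\mu,r_0)$-rescaling*. It preserves the relation $F=m/r^2$ and the integral $\iint d\,r^{-2}\,dr\,dt$, and it divides $\kappa$ by $\mu$.

### The entropy budget

**From now on we assume, for contradiction, that the solution in Theorem 1.1 is global.** Note that $W\ge|E|$ and $K\le W$.

**Lemma 2.2.** *There are arbitrarily large $T$ such that, with $A=\int_0^TW\,dt$,*

$$T\lesssim A,\qquad W(T)\le A\log^2A,\qquad\sup_{[0,T]}I\lesssim A^2,\qquad\int_0^T\!\!\int_0^\infty\frac d{r^2}\,dr\,dt\lesssim\log A .$$

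*Proof.* The first bound is clear. The second holds for arbitrarily large $T$, because solutions of $A'>A\log^2A$ blow up. The third follows from $I''=4K-2W\le2W$.

By the $H$-theorem, the last integral is at most $8\pi\big(\iint f_0\log f_0-\iint f(T)\log f(T)\big)$. Comparison with a Gaussian gives $\iint f\log f\ge-C\log(2+I+K)$. ∎

Below, $T$ always denotes a large time of this kind.

## 3. Small entropy production implies weak collisions

Call an axisymmetric function $\psi(v)$ *admissible* if its Hessian is a multiple of the identity at each point of the axis $q=0$.

**Lemma 3.1.** *If $\psi$ is admissible and $|\nabla_v^k\psi|\le c^{-k}$ for $k=1,2,3$, then*

$$|\mathcal C[\psi]|\lesssim\kappa r^{-2}\big(c^{-5/2}(bd)^{1/2}+d\big).$$

*Proof.* By scaling in $v$ we may take $c=1$. Let $k(z)=|z|^2\langle z\rangle^{-3}$. We first show that the double integral in (2.2) is $\lesssim\iint gg_*k$.

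Its kernel is $\lesssim1/|z|\lesssim k(z)$ for $|z|\ge1$. The Hessian of $\psi$ is within $O(q)$ of a multiple of the identity, and $\Pi z=0$. So for $|z|\le1$ the kernel is $\lesssim\min(1,q+q_*)^2$.

By axial symmetry we may average this last contribution over the angle $\theta$ between the two tangential velocities. We have

$$|z|^2=z_0^2+4qq_*\sin^2(\theta/2),\qquad z_0^2=z_1^2+(q-q_*)^2,$$

and only $z_0\le1$ matters.

- If $q+q_*\le4$, then $k\gtrsim|z|^2$, whose average is at least $q^2+q_*^2$.
- If $q+q_*>4$, then $q,q_*\ge3/2$. The angles with $|z|\le1$ have measure $\lesssim(qq_*)^{-1/2}$. Those with $1\le|z|\le3$ have measure $\gtrsim(qq_*)^{-1/2}$.

This proves the first claim.

Next, the field $\Xi(z)=k(z)z_1\Pi e_1$ is orthogonal to $z$. It satisfies $\operatorname{div}\Xi=k-3z_1^2\langle z\rangle^{-3}$ and $|z||\Xi|^2\le z_1^2$. Integration by parts gives

$$2\iint gg_*\operatorname{div}\Xi=-\iint gg_*\,Z\cdot\Xi\le(bd)^{1/2}.$$

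Hence $\iint gg_*k\lesssim b+d$, and (2.2) finishes the proof. ∎

To produce admissible functions, fix a smooth odd $\varsigma$ with $0\le\varsigma'\le1$, such that $\varsigma(\xi)=\xi$ near $0$ and $\varsigma'=0$ for $|\xi|\ge1$. For $0<\varepsilon\le1$ put

$$\psi^\varepsilon(w,q)=\frac12\sum_\pm\psi\big(w\pm\varepsilon\varsigma(q/\varepsilon),\,q\big). \tag{3.1}$$

Suppose $\psi$ is smooth with bounded derivatives and is independent of $q$ near $q=0$. Near the axis, $\psi^\varepsilon=\frac12(\psi(w+q)+\psi(w-q))$ is even in $q$ and solves the wave equation. Thus $\psi^\varepsilon$ is smooth in $v$ and admissible, and its first three derivatives are $O(\varepsilon^{-2})$.

## 4. A time-averaged bound on the phase-space density

This is the only place where (1.2) is used. Fast particles from the tail keep crossing the core, and they prevent it from being extremely cold.

**Proposition 4.1.** *There is $C_0$ such that, with $\Lambda(B)=B^{C_0\log\log B}$, for all $B\ge A^4$,*

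$$\int_0^T\!\!\iint f\log_+^2\frac f{\Lambda(B)}\,dx\,dv\,dt\lesssim B^{-1/5}.$$

*Proof.* It suffices to prove

$$\int_0^T\!\!\iint_{f>\Lambda(B)}f\lesssim B^{-1/4} \tag{4.1}$$

and then to sum over the levels $\Lambda(2^kB)$.

*Step 1: fast particles are present.* Let $V=B^7$ and

$$h=\chi\Big(\frac{|v|}{4V}\Big)\chi\Big(3+\frac wV\Big),\qquad\theta(t,r)=M-\int_r^\infty\chi(r'/B)\,\sigma\,dr',$$

$$\psi=\theta\,h\,\big(1-\chi(2Br)\big)\,\chi(r+8Vt-9VT).$$

On the support of $h$ we have $-8V\le w\le-V$. There the last two factors of $\psi$ are nonincreasing along $\mathcal T$, and

$$\mathcal Th\le\frac C{r^2V},\qquad\mathcal T\theta\le-V\sigma\chi(r/B)+C\,\mathbf 1_{r\le2B}\Big(|j|+B^{-1}\!\int|j|\,dr\Big).$$

By (1.2), $f_0\ge\lambda:=B^{-C\log\log B}$ on the support of $\psi(0)$. The function $\Gamma=(1-f/\lambda)_+^3$ is convex and nonincreasing in $f$, so $\mathcal T\Gamma\le\bar a:\nabla_v^2\Gamma$. Moreover,

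$$\int\psi\,\bar a:\nabla^2\Gamma\,dv=\int\Gamma\big(\bar a:\nabla^2\psi+2\operatorname{div}\bar a\cdot\nabla\psi-8\pi f\psi\big)dv\lesssim\rho,$$

because $\int_{|v|\le8V}|\bar a|\lesssim V^2\rho$ and $\int_{|v|\le8V}|\operatorname{div}\bar a|\lesssim V\rho$.

We integrate $\mathcal T(\Gamma\psi)$ over time and phase space, using $\Gamma\psi=0$ at $t=0$ and $\iint|j|\,dr\,dt\lesssim A$. This gives

$$\frac V{B^2}\int_0^T\!\!\int_{1/B}^B\sigma\int\Gamma h\,dv\,dr\,dt\lesssim T+V^3T^2+B^2V^3A\lesssim B^3V^3. \tag{4.2}$$

*Step 2: good points.* Call $(t,r)$ *good* if

$$B^{-1}\le r\le B,\qquad\sigma>0,\qquad\int\Gamma h\,dv\le V^3/B,\qquad b+d\le B^4\sigma .$$

The other points have $\sigma\,dr\,dt$-measure $O(B^{-1/4})$. Indeed:

- $m(t,1/B)\le(2W/B)^{1/2}$, and the mass outside $r=B$ is at most $I/B^2$.
- The third condition is covered by (4.2).
- The fourth is covered by Lemma 2.2 and the bound $\iint rb\,dr\,dt\lesssim A^2$, which follows from (2.3) with $\zeta=r$.

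The velocities $|v|>B$ contribute $O(A/B^2)$ to (4.1).

*Step 3: regularity at a good point.* On at least half of the ball $|v+3Ve_1|\le V$ we have $g\ge\lambda':=\lambda B^{-2}$. Let $h_0=\chi(|v|/B)$ and $\beta(s)=\int_0^s\min(1,\lambda'/s')\,ds'$. In the definition of $d$, replace $gg_*$ by the smaller weight $h_0h_*\,g\min(g_*,\lambda')$ and expand the square. We get

$$d\ge c\lambda'V^2\int h_0\frac{|\nabla g|^2}g-2\iint h_0h_*\,\Phi:\nabla g\otimes\nabla\beta(g)_* .$$

Integrate the last term by parts in both variables. Since $|\nabla\nabla_*(h_0h_*\Phi)|\lesssim V^{-2}$, Jensen's inequality bounds it by $C\lambda'V\sigma\log(2+\sigma/\lambda')$. For $G=g/\sigma$, the Sobolev inequality applied to $\sqrt G$ then gives

$$\|G\|_{L^3(|v|\le B)}\lesssim\lambda^{-1}\log(2+\sigma).$$

Let $P=B/\lambda$. The variance of $w$ under $G$ is $b/(2\sigma^2)\le B^4/\sigma$. Use Hölder's inequality within distance $\sigma^{-3/8}$ of the mean of $w$, and Chebyshev's inequality elsewhere. This yields

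$$\int_{|v|\le B}G\lesssim P^4\sigma^{-1/4}\log(2+\sigma),$$

which is $O(1/B)$ if $\sigma\ge P^{30}$. If instead $\sigma\le P^{30}$, then

$$\int_{|v|\le B,\ g>P^{33}}G\le P^{-6}\|G\|^3_{L^3(|v|\le B)}\lesssim1/B .$$

Since $f\le B^2g$ at good points, (4.1) holds as soon as $\Lambda(B)\ge P^{35}$. ∎

## 5. A rigidity theorem

Fix a sequence $\Theta_n\to\infty$ and a free ultrafilter on $\mathbb N$. All limits, and the phrase "for large $n$", refer to this ultrafilter. A sequence $a_n\ge0$ is

- *negligible* if $\lim\log a_n/\log\Theta_n<0$;
- *moderate* if this limit is $\le0$, that is, if $a_n\le\Theta_n^{o(1)}$.

Finite sums of negligible sequences are negligible, and so are their products with moderate ones. Products of non-negligible sequences are non-negligible.

Let $(g_n,F_n,\kappa_n)$ be rescalings and time translations of our solution, defined on time intervals exhausting $\mathbb R$. We assume that $1/\kappa_n$ is moderate, and that on each compact $\mathcal K\subset\mathbb R\times(0,\infty)$:

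- **(H1)** $m_n+F_n\le C_{\mathcal K}$.
- **(H2)** $\int_{\mathcal K}\big(b_n+m_n\int g_n|v|^2dv\big)$ is moderate.
- **(H3)** $\kappa_n^2\int_{\mathcal K}d_n$ is negligible.
- **(H4)** $\int_{\mathcal K}\int_{|w|\ge C_{\mathcal K}}g_n|w|\,dv$ is negligible.

**Theorem 5.1.** *Assume also that $F_n=m_n/r^2$. Let $a_n\in[\frac12,1]$, and let $\delta_n\in(0,1]$ be non-negligible. Then the following cannot both hold:*

1. *$m_n(0,1)\ge a_n+\delta_n$;*
2. *for each $S$ there is $c_S>0$ such that $m_n(t,c_S)\le a_n$ for $|t|\le S$ and large $n$.*

In words, even a very thin layer of mass cannot stay away from the centre. We prove this in five steps, and often omit the index $n$.

Let $\Sigma$ be the set of points $(t,r,v)$ all of whose neighbourhoods have non-negligible $g_n\,dv\,dr\,dt$-measure. It is closed and axisymmetric, and compact sets disjoint from it have negligible measure.

Let $\psi(t,r,w,q)$ be smooth, compactly supported in $(r,v)$, and independent of $q$ near $q=0$. Then $\mathcal T(\psi^\varepsilon)=(\mathcal T\psi)^\varepsilon+O(\varepsilon)$. Take $\varepsilon=\Theta_n^{-c}$ with $c>0$ small enough. By Lemma 3.1 and (H1)–(H3), the density $\alpha=\int g\psi^\varepsilon dv$ satisfies, on a given bounded time interval,

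$$\partial_t\alpha+\partial_r\!\int gw\psi^\varepsilon dv=\mathfrak s:=\int g\,(\mathcal T\psi)^\varepsilon dv+\mathfrak e,\qquad\|\mathfrak e\|_{L^1_{t,r}}\text{ negligible}. \tag{5.1}$$

### Step 1: propagation

*Let $(\bar t,\bar r,\bar v)\in\Sigma$. For small $|\tau|$ there is $(\bar t+\tau,r,v)\in\Sigma$ with*

$$|r-\bar r-\tau\bar w|\le C\tau^2,\qquad|w-\bar w|+|q-\bar q|\le C|\tau| .$$

*If $\bar q=0$, the constants are locally uniform. If in addition $F_n\ge a$ near $(\bar t,\bar r)$, we can arrange that $(w-\bar w)/\tau\le-a+C\tau^2$.*

By time reversal we may take $\tau>0$. For small $h$ put $s=t-\bar t+h$, and consider for $s\ge0$ the moving box

$$|w-\bar w|\le h+Cs,\qquad|q-\bar q|\le h+Cs,\qquad|r-\bar r-\bar w(t-\bar t)|\le h+2hs+Cs^2 .$$

Let $\psi$ be the product, over these inequalities, of $\chi\big(1+(\text{left side}-\text{right side})/h\big)$. If $C$ bounds the coefficients of $\partial_w$ and $\partial_q$ in $\mathcal T$, then $\mathcal T\psi\ge0$.

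By (5.1), $\int\alpha\,dr$ is nondecreasing up to a negligible error. The box contains a neighbourhood of the given point, so $\int\alpha\,dr$ is non-negligible, uniformly for $\bar t+h\le t\le\bar t+2\tau$. Thus $\operatorname{supp}\psi$ meets $\Sigma$ at a time within $h$ of $\bar t+\tau$. Now let $h\to0$.

If $\bar q=0$, then $q\lesssim h+\tau$ on the support. We may therefore add the inequality $w-\bar w\le h-a(t-\bar t)+C'(h+\tau)^2s$ to the box, which gives the last assertion.

### Step 2: the support is cold

*There are a closed set $\Sigma'\subset\mathbb R\times(0,\infty)$ and a continuous function $u$ on it such that*

$$\Sigma=\{(t,r,u(t,r)e_1):(t,r)\in\Sigma'\}.$$

Define $\Sigma_2$ in the same way as $\Sigma$, using the measure $gg_*\,dv\,dv_*\,dr\,dt$. We establish four properties.

**(a)** *$\Sigma_2$ is invariant under rotations of $z\ne0$ at fixed $v+v_*$.*

We have $d=16\iint|z|^{-1}|\Pi\nabla_z\sqrt{gg_*}|^2$, and $\int_{\mathcal K}d$ is negligible. By the Poincaré inequality on the sphere, $\sqrt{gg_*}$ equals its mean over $z/|z|$ up to an error that is negligible in $L^2_{loc}(\{z\neq0\})$. This gives (a).

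For the next two properties, take two test functions $\psi,\psi'$ in (5.1). Then

$$\frac d{dt}\iint_{r<r'}\alpha(r)\alpha'(r')=-\iiint gg_*(w-w_*)\,\psi^\varepsilon\psi'^\varepsilon_*\,dv\,dv_*\,dr+\iint_{r<r'}\big(\mathfrak s(r)\alpha'(r')+\alpha(r)\mathfrak s'(r')\big). \tag{5.2}$$

**(b)** *If $(t,r,v,v_*)\in\Sigma_2$ and $w\ne w_*$, then $(t,r,v)\in\Sigma$.*

Otherwise take small bumps $\psi,\psi'\ge0$ at the two points, compactly supported in time, with $\operatorname{supp}\psi$ disjoint from $\Sigma$. Then $\|\mathfrak s\|_{L^1}$ is negligible, hence so is $\sup_t\int\alpha\,dr$. The corresponding quantities for $\psi'$ are bounded. Integrating (5.2) in time contradicts $(t,r,v,v_*)\in\Sigma_2$.

**(c)** *If $(t,r,v)$ and $(t,r,v_*)$ lie in $\Sigma$ and $w>w_*$, then $(t,r,v,v_*)\in\Sigma_2$.*

Move both points back to time $t-\tau$ by Step 1. Start boxes $\psi,\psi'$ from the resulting points, with $h\ll\tau^2$. They stay within $O(\tau^2)$ of the lines through $(t,r)$ with slopes $w$ and $w_*$.

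Hence $\iint_{r<r'}\alpha\alpha'$ is non-negligible at time $t-\tau/2$ and is zero at time $t+\tau$. The last term of (5.2) is nonnegative up to a negligible error, so the time integral of the triple integral is non-negligible. Since $\tau$ is arbitrarily small and $g$ is axisymmetric, (c) follows.

**(d)** *If $(t,r,v)\in\Sigma$, then $(t,r,v,\hat v)\in\Sigma_2$, where $\hat v=(v_1,-v_2,-v_3)$.*

This follows from axial symmetry and the Cauchy–Schwarz inequality in $(t,r)$.

Now consider a nonempty fibre of $\Sigma$ over a point $(t,r)$. Suppose it contains $v\ne v_*$, with $w\ne w_*$ or $v_*=\hat v$. By (a)–(d) and closedness, it contains the whole sphere with diameter $[v,v_*]$.

By (H4), $w$ has a finite supremum $w^+$ and a finite oscillation $\Delta$ on the fibre. Suppose $\Delta>0$. Then the fibre contains spheres of radius $R\ge\Delta/3$ whose highest value of $w$ is arbitrarily close to $w^+$. If such a sphere has centre $v_c$, the fibre also contains the sphere with diameter $[v_c+Re_1,v_c+Re_2]$. That sphere reaches higher by $(\sqrt2-1)R/2$, which is impossible.

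So $\Delta=0$, and (d) forces $q=0$. The function $u$ is locally bounded and has a closed graph, so it is continuous.

Steps 1 and 2 did not use the relation $F_n=m_n/r^2$.

### Step 3: no mass at large tangential speed

*The integral $\int_{\mathcal K}m\int_{q\ge1}g\,dv$ is negligible.*

By (H4) we may restrict to $|w|\le C_{\mathcal K}$. Let $p_n(R)$ be the contribution of $R\le q<2R$, and let the dyadic number $R_n\ge1$ maximize $Rp_n(R)$. The integral is at most $2R_np_n(R_n)$, while $R_n^2p_n(R_n)$ is moderate by (H2).

If the claim fails, then $R_n$ is moderate and $p_n(R_n)$ is non-negligible. Some time interval of length $1/R_n$ then carries a non-negligible part of $p_n(R_n)$. Centre time on that interval and rescale with units $(\mu,r_0,V)=(1,1,R_n)$. Hypotheses (H1)–(H4) persist, and $1/\kappa_n$ remains moderate. The new sequence has non-negligible mass on a compact set with $1\le q\le2$, which contradicts Step 2.

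### Step 4: integral curves are concave

*Let $y(t)$ be a $C^1$ curve in $\Sigma'$ with $y'=u(t,y)$. If $F_n\ge a\ge0$ near a point of the curve, then $y+at^2/2$ is concave near that point. In particular, $y$ is concave.*

Iterate Step 1 and let the step size tend to zero. Through each nearby point of $\Sigma'$ we obtain an integral curve $Y$ of $u$ in $\Sigma'$ for which $Y+at^2/2$ is concave. It is defined, forward and backward, for a locally uniform time. Let a tilde denote the addition of $at^2/2$.

Suppose $\tilde y$ is not concave on a short interval. Lower one of its chords slightly, choosing a regular value by Sard's theorem. We obtain an affine function $l$ and times $t_1<t_2$ with

$$\tilde y(t_i)=l(t_i),\qquad\tilde y'(t_1)<l'<\tilde y'(t_2).$$

Let $Y_i$ be a curve as above through $(t_i,y(t_i))$. By concavity, $\tilde Y_1'<l'<\tilde Y_2'$ on $[t_1,t_2]$. Hence $Y_1(t_1)>Y_2(t_1)$ and $Y_1(t_2)<Y_2(t_2)$. The two curves therefore meet with different velocities, contradicting Step 2.

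### Step 5: proof of Theorem 5.1

Assume 1 and 2. Let $\nu_n$ and $\iota_n$ be $\sigma_n$ and $j_n$ multiplied by $\delta_n^{-1}\mathbf 1_{a_n<m_n<a_n+\delta_n}$. Then $\partial_t\nu_n+\partial_r\iota_n=0$ and $\int\nu_n\,dr\le1$. Also, $\nu_n(0)$ is a probability density on $[c_1,1]$.

Since $1/\delta_n$ is moderate, (H4) and Steps 2 and 3 show that $\nu_n$ converges to a nonzero measure $\nu$ supported in $\Sigma'$, with

$$\partial_t\nu+\partial_r(u\nu)=0 .$$

Let $(t,r)\in\operatorname{supp}\nu$. Apply this equation in a narrow cone around the direction $u(t,r)$. It shows that $\operatorname{supp}\nu$ contains a point $(t+\tau,\,r+\tau u(t,r)+o(\tau))$, locally uniformly and for both signs of $\tau$. Peano's construction therefore gives a maximal integral curve $y$ of $u$ in $\operatorname{supp}\nu$.

This curve is concave by Step 4, and it stays away from $0$ on bounded time intervals by assumption 2. So it is defined on all of $\mathbb R$. A positive concave function on $\mathbb R$ is constant. Thus $y\equiv y_0$ and $u(t,y_0)=0$ for all $t$.

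By (H4), locally $|\partial_tm_n|\le C\partial_rm_n$ up to an error negligible in $L^1$. Hence $m_n$ converges in $L^1_{loc}$ to some $m_\infty$, and local averages of $m_n$ in $r$ are Lipschitz in $t$ up to $o(1)$. This has two consequences.

- We have $m_\infty\ge\frac12$ for $r>y_0$, because the line $r=y_0$ lies in $\operatorname{supp}\nu$.
- We have $m_\infty=0$ for $r<y_0$. Otherwise $F_n\ge a>0$ near some point of that line, contradicting Step 4.

Let $\mathcal G$ and $\mathcal F$ be the limits of $g_n$ and $F_ng_n$ as measures. They are supported in $\Sigma$. By (H4) and Step 3, no part of $F_ng_n$ is lost at infinite velocity. Since $F_n\sigma_n=\partial_r(m_n^2)/(2r^2)$, the measure $\mathcal F$ gives the set $\{r=y_0,\ v=0\}$ mass at least $1/(8y_0^2)$ per unit time.

Take $0\le\vartheta\in C_c^\infty(\mathbb R)$, not identically zero, and apply (5.1) to

$$\psi=\vartheta(t)\,\chi(|r-y_0|/h)\,\chi(|w|/h)\,\chi(q)\,w .$$

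In the limit $n\to\infty$ we obtain $\langle\mathcal G,(\partial_t+w\partial_r)\psi\rangle=\langle\mathcal F,\partial_w\psi\rangle$. The left side is $O(h)$. As $h\to0$, the right side tends to $\langle\mathcal F,\vartheta\mathbf 1_{r=y_0}\rangle>0$. This contradiction proves Theorem 5.1. ∎

## 6. The core and its evaporation

### Choice of scale

Let $\ell(r)=1+\log_+(1/r)$. For $p\ge2$ define

$$J(\mu,r)=\mu^{3-1/p}\,r^{-3/2}\,\ell(r)^{-p}\,\big|\{t\le T:m(t,r)\ge\mu\}\big|,\qquad J_*=\sup_{\mu,r>0}J .$$

The supremum is finite because $m\le\min(M,C_Tr^3)$.

**Lemma 6.1.** *We have $A\le C_pJ_*$, with $C_p$ independent of $T$.*

*Proof.* Let $a(r)=c_0r^{1/2}/\ell(r)$. Choose $R_1$, and then $c_0$, so that $M^2/R_1+\int_0^{R_1}a^2r^{-2}dr\le|E|$. Since $|E|\le W$, we get $W\le\int_0^{R_1}m^2\mathbf 1_{m>a}\,r^{-2}dr$. Summing over dyadic values of $m$ gives

$$A\lesssim J_*\int_0^{R_1}r^{-1/2}\ell(r)^pa(r)^{-1+1/p}dr\le C_pJ_* .\qquad∎$$

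Now let $p=n\to\infty$. Choose $T=T_n$ so large that $2C_p\le\log A$ and $p\le\log\log A$. Pick $(\mu,r_0)$ with $J(\mu,r_0)\ge J_*/2$, and set

$$\tau_0=r_0^{3/2}\mu^{-1/2},\qquad N=\tau_0^{-1}\big|\{t\le T:m(t,r_0)\ge\mu\}\big|,\qquad\Theta=\mu^2N .$$

Then

$$\Theta\ge\frac A{\log A}\,\mu^{-1/2+1/p}\,\ell(r_0)^p. \tag{6.1}$$

Since $\mu\le M$, both $\Theta$ and $N$ tend to infinity. We use this $\Theta=\Theta_n$ in Section 5. From (6.1), $J(\mu,r_0)\ge A/\log A$ and $T\lesssim A$ we get

$$A+\mu^{-1}\le\Theta^3,\qquad\ell(r_0)\le\Theta^{o(1)},\qquad A\mu^{-5/2}\le\Theta^{o(1)}N,\qquad r_0+\tau_0\lesssim\log A. \tag{6.2}$$

Define the moderate quantities

$$L_0=\log\Theta+\ell(r_0),\qquad L=L_0\log^2\Theta .$$

Each of $A$, $N$, $\mu^{\pm1}$, $r_0^{\pm1}$ and $\tau_0^{\pm1}$ is at most $e^{CL_0}$.

**We now apply the $(\mu,r_0)$-rescaling and keep the same letters.** The time interval becomes $[0,T']$ with $T'=T/\tau_0$. The total mass is $M/\mu$, and $\kappa=1/\mu$. The set $\{t:m(t,1)\ge1\}$ has measure $N$. The choice of $(\mu,r_0)$ and Lemma 2.2 give

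$$\big|\{t:m(t,r)\ge a\}\big|\le2N\,a^{-3+1/p}\,r^{3/2}\Big(\frac{\ell(r_0r)}{\ell(r_0)}\Big)^p, \tag{6.3}$$

$$\iint\frac{\kappa^2d}{r^2}\,dr\,dt\le N\Theta^{-1+o(1)}. \tag{6.4}$$

Let $\omega(r)=(\ell(r_0)/\ell(r_0r))^{p+2}$ for $r\le1$, and $\omega(r)=1$ for $r\ge1$. This weight is nondecreasing, and

$$1/\omega(r)\le\big(1+\log_+(1/r)/\ell(r_0)\big)^{p+2}. \tag{6.5}$$

In particular, $1/\omega(e^{-2L})\le(C\log^3\Theta)^{p+2}$ is moderate.

**Lemma 6.2.** *We have*

$$\iint\omega\Big(r^{1/2}b+r^{-1/2}m\int g|v|^2dv\Big)dr\,dt\le N\Theta^{o(1)}. \tag{6.6}$$

*Proof.* Use (2.3) with $\zeta=r^{1/2}\omega$. In terms of the unscaled $I$ and $K$, the boundary terms are

$$\lesssim\mu^{-5/2}I^{1/4}K^{1/2}\lesssim\mu^{-5/2}A\log A,$$

which is acceptable by (6.2).

Since $\omega'\ge0$, integration by parts bounds the gravitational term by $\iint\omega m^3r^{-5/2}dr\,dt$. By (6.3),

$$\int m^3dt\le6p\,(M/\mu)^{1/p}N\,r^{3/2}\big(\ell(r_0r)/\ell(r_0)\big)^p .$$

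So the region $r\le\max(1,1/r_0)$ contributes at most $N\Theta^{o(1)}(\ell(r_0)+\log_+r_0)$. In the remaining region, the bound $m\le M/\mu$ gives a contribution $\lesssim A\mu^{-5/2}$. ∎

### Evaporation

We construct an upper bound for the escape velocity. Let

$$F^*(t,r)=2\int_r^\infty m(t,R)R^{-3}dR .$$

Then $F^*\ge F$, and $F^*$ is nonincreasing in $r$. Let $\gamma(s)$ solve $\gamma'=1+\gamma^{-1/2}$ with $\gamma(0)=r$, and put

$$U_+(t,r)=1+\int_0^{T'-t}F^*(t+s,\gamma(s))\,ds .$$

Then $\partial_rU_+\le0$ and $(\partial_t+(1+r^{-1/2})\partial_r)U_+=-F^*$. Define $U_-$ in the same way with time reversed. Let $\mathcal E(t,r)$ be the set of velocities with

$$w\ge U_++4r^{-1/2}\qquad\text{or}\qquad-w\ge U_-+4r^{-1/2}.$$

**Lemma 6.3.** *We have*

$$\int_0^{T'}\!\!\int_{e^{-2L}}^{e^{2L}}\!\int_{\mathcal E}g\,\frac{|w|}r\,dv\,dr\,dt\le N\Theta^{-1/2+o(1)}. \tag{6.7}$$

*Proof.* By time reversal it suffices to treat $w>0$. Let $\Psi(s)=1-\chi(s-1)$ and

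$$Y=r^{1/2}(w-U_+),\qquad\xi=r^{1/2}q,\qquad P=\frac12\sum_\pm\Psi\big(Y\pm\varsigma(\xi)\big).$$

As in (3.1), $P$ is admissible. It vanishes for $Y\le1$, equals $1$ for $Y\ge4$, and satisfies $|\xi P_\xi|\le P_Y$.

Where $Y\ge1$ we have $w\ge1+r^{-1/2}$, so $(\partial_t+w\partial_r)U_+\le-F$. Therefore

$$\mathcal TY\ge\frac w{2r}Y,\qquad\mathcal T\xi=-\frac w{2r}\xi,\qquad\mathcal TP\ge0 .$$

Let $\zeta(r)$ increase from $0$ to $1$ linearly in $\log r$ on $[e^{-2L},e^{2L}]$, and be constant on either side. Apply (2.1) to $\zeta P$, and use Lemma 3.1 with $c=r^{-1/2}$. The part of (6.7) with $w>0$ is at most

$$CL\Big[\frac M\mu+\iint_{r\ge e^{-2L}}\Big(\Big(\frac{\kappa^2d}{r^2}\Big)^{1/2}(r^{1/2}b)^{1/2}+\mu\frac{\kappa^2d}{r^2}\Big)dr\,dt\Big].$$

Now use $M/\mu\le M^2N/\Theta$ together with (6.4)–(6.6). ∎

## 7. Proof of Theorem 1.1

### Choice of time

Define, for $t\in[0,T']$,

$$u_1=\int\frac{\kappa^2d}{r^2}dr,\qquad u_2=\int_{e^{-2L}}^\infty\!\Big(r^{1/2}b+r^{-1/2}m\!\int g|v|^2dv\Big)dr,\qquad u_3=\int_{e^{-2L}}^{e^{2L}}\!\int_{\mathcal E}g\frac{|w|}r\,dv\,dr .$$

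Let $m_e(t,R)=(m(t,R)-R^{3/4})_+$. By (6.3), $\int m_e\,dt\lesssim NR^{1/2}$ for $R\ge1$. Extend these functions by zero in $t$. For integers $S\ge1$ put

$$\mathcal Z_S(t_0)=\int_1^\infty R^{-3}\!\int_{|t-t_0|\le R+S}m_e\,dt\,dR+\sum_{i=1}^3\frac N{\|u_i\|_{L^1}}\int_{|t-t_0|\le S}u_i\,dt,$$

omitting any term with $u_i\equiv0$. Then $\int\mathcal Z_S\,dt_0\lesssim SN$.

Hence there is a time $t_0$, at distance at least $N/4$ from $0$ and $T'$, such that $m(t_0,1)\ge1$ and $\sum_SS^{-3}\mathcal Z_S(t_0)\lesssim1$. Translate time so that $t_0=0$. By (6.4)–(6.7), for every fixed $S$,

$$\int_{-S}^S(u_1+u_3)\,dt\ \text{ is negligible},\qquad\int_{-S}^Su_2\,dt\ \text{ is moderate}. \tag{7.1}$$

**Lemma 7.1.** *For fixed $S,R\ge1$, large $n$ and $|t|\le S$,*

$$m(t,R)+\int_{-S}^S\!\int_R^{2R}\!\!\int g|w|\,dv\,dr\,dt\le C_{S,R},\qquad U_\pm(t,r)\le C_S(1+r^{-1/2})\quad(r>0).$$

*Proof.* For $r\ge1$ we have $\gamma(s)\ge1+s$. Using $m\le R^{3/4}+m_e$, we get $U_\pm(t,r)\le C+2\mathcal Z_S(0)\le C_S$.

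The bound on $\mathcal Z_S(0)$ also controls $\int_{-S}^SF^*(t,1)\,dt$. By monotonicity of $m$, it controls $\int_{-S}^Sm(t,2R)\,dt$ as well. Splitting the velocities into $\mathcal E$ and its complement now bounds the flux integral.

The function $R^{-1}\int_R^{2R}m\,dr$ is therefore bounded in $W^{1,1}(-S,S)$. This bounds $m(t,R)$.

Finally, for $r\le1$ we have $F^*(t,r)\le m(t,1)r^{-2}+F^*(t,1)$. The curve $\gamma$ reaches $1$ within unit time, and $\int\gamma^{-2}ds\le2r^{-1/2}$. This gives the bound on $U_\pm$ for $r\le1$. ∎

### The core does not fall too far

**Lemma 7.2.** *For fixed $S$ and large $n$, we have $m(t,e^{-L})<\frac12$ for all $|t|\le S$.*

*Proof.* We first work in the original units. Let $\eta(f)=(f\log f-f+1)\mathbf 1_{f>1}$ and $f^+=(f-1)_+$. As in [GGIV],

$$\int Q(f,f)\,\eta'(f)\,dv=-\iint\frac{f_*}f\,\Phi:\nabla f^+\otimes\nabla f^++8\pi\int ff^+\le8\pi\rho .$$

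Indeed, after restricting to $f_*>1$ and symmetrizing, the double integral is at least $\iint\Phi:\nabla f^+\otimes\nabla f_*^+=8\pi\int(f^+)^2$.

Thus $H(t)=\iint\chi(|x|/r_0)\,\eta(f)$ satisfies

$$H'\le\frac C{r_0}\iint_{r_0\le|x|\le2r_0}|w|\,\eta(f)+8\pi\int_{|x|\le2r_0}\rho .$$

Bound $H(t)$ by its average over the preceding interval of length $\tau_0$, plus the integral of this right side over that interval. Take $B=e^{C_1L_0}$ with $C_1$ large, and use

$$\eta(f)\le f\log\Lambda(B)+f\log_+(f/\Lambda(B)).$$

By Lemma 7.1, the first part and the source contribute at most $C_S\mu(\log\Lambda(B)+\tau_0)$. By Proposition 4.1 and the Cauchy–Schwarz inequality, the second part contributes at most $C(\tau_0^{-1}+r_0^{-1})(AB^{-1/5})^{1/2}\le\mu$. So, throughout the time window,

$$H\le C_S\,\mu L_0\log L_0=o(\mu L).$$

Return to the rescaled units, which change the phase-space density by a factor $e^{O(L_0)}$. Let $r_*=e^{-L}$. The bound on $H$ shows that, uniformly for $|t|\le S$, the part of $\{r\le1\}$ where this density exceeds $r_*^{-1/4}$ has mass $o(1)$. The set $\{r\le2r_*,\ |v|\le r_*^{-3/4}\}$ has phase-space volume $O(r_*^{3/4})$, so it also has mass $o(1)$. Consequently,

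$$m(t,2r_*)\ge\tfrac14\quad\Longrightarrow\quad k(t):=\int_0^{2r_*}m\int g|v|^2\,dv\,dr\gtrsim r_*^{-3/2}. \tag{7.2}$$

On the other hand, (6.5), (6.6) and $N=e^{o(L)}$ give $\int k\,dt\le r_*^{1/3}$.

Let $y(t)=\int\chi(r/r_*)\,m\sigma\,dr$, so that $m(t,r_*)^2\le2y\le m(t,2r_*)^2$. Since $\partial_t(m\sigma)+\partial_r(mj)=0$, we have $|y'|\le C_Sr_*^{-1}k^{1/2}$. Where $y\ge\frac1{32}$, (7.2) improves this to $|y'|\le C_Sr_*^{-1/4}k$.

Hence the variation of $y$ above the level $\frac1{32}$ is $O(r_*^{1/12})$. By (7.2) and the bound on $\int k\,dt$, also $y<\frac1{32}$ somewhere in $[-S,S]$. Therefore $y<\frac18$ on $[-S,S]$, which proves the lemma. ∎

### Conclusion

For $a\in[\frac12,\frac34]$ let $R(t,a)=\min\{r:m(t,r)\ge a\}$. There are two cases.

**Case 1: for every $S$, $\lim_n\inf_{|t|\le S}R(t,\frac34)>0$.** By (7.1) and Lemma 7.1, the rescaled solutions satisfy (H1)–(H4), and $1/\kappa=\mu\le M$. Both conditions of Theorem 5.1 hold with $a_n=\frac34$ and $\delta_n=\frac14$. This is a contradiction.

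**Case 2: for some $S$, $\inf_{|t|\le S}R(t,\frac34)\to0$.** Put

$$h(a)=\sup_{|t|\le2S}(2S-|t|)\,R(t,a)^{-3/2}.$$

This function is nonincreasing, and $h(\frac34)\to\infty$. By Lemma 7.2, $h(\frac12)\le2Se^{3L/2}$.

Divide $[\frac12,\frac34]$ into $\lceil L\rceil$ intervals of equal length $\delta$. Then $\delta$ is non-negligible, and one of these intervals $[a,a+\delta]$ satisfies $h(a)\le e^2h(a+\delta)$. Choose $t_1$ such that $r_1=R(t_1,a+\delta)$ satisfies

$$(2S-|t_1|)\,r_1^{-3/2}\ge\tfrac12h(a+\delta).$$

Then $e^{-L}\le r_1\to0$. For $|t-t_1|\le\frac12(2S-|t_1|)$ we have

$$R(t,a)^{-3/2}\le\frac{2h(a)}{2S-|t_1|}\le4e^2r_1^{-3/2}. \tag{7.3}$$

Centre time at $t_1$ and apply the $(1,r_1)$-rescaling. The interval in (7.3) acquires half-length at least $h(\frac34)/4\to\infty$. The rescaling preserves $\kappa$, the values of $m$, and the three space-time integrals in (7.1).

For large $n$, each compact set in the new variables comes from the region $|t|\le2S$, $e^{-2L}\le r\le1$. So (7.1) and Lemma 7.1 again give (H1)–(H4). Condition 1 of Theorem 5.1 holds by the definition of $r_1$, and condition 2 holds by (7.3). This is again a contradiction.

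The solution is therefore not global, and Proposition 2.1 gives $\|f(t)\|_X\to\infty$ as $t\uparrow T_*<\infty$. ∎
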